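\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main_thm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\U}{\textnormal{U}}
\newcommand{\rad}{\textnormal{rad}}
\newcommand{\sk}{\textnormal{sk}}

\begin{document}

\title{Quasi-representations and laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Groups that obey a law are Ulam stable, and their second bounded cohomology vanishes with all
separable dual coefficients.
\end{abstract}

\maketitle

Let $G$ be a group. The {\em defect} of a map $f:G \to \U(d)$ is the supremum over $g,h \in G$ of
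$\|f(gh)-f(g)f(h)\|$, measured in the operator norm. One calls $G$ {\em Ulam stable} if maps of small
defect are uniformly close to homomorphisms, with estimates that do not depend on $d$; see \cite{BOT}.

A {\em law} of $G$ is a nontrivial reduced word in a free group that becomes trivial under every
substitution of elements of $G$. Solvable groups have laws. So do the free Burnside groups $B(m,n)$,
which are non-amenable when $m \ge 2$ and $n\ge 665$ is odd \cite{Adyan}.
Calegari \cite{Calegari} showed that a law forces stable commutator length to vanish. By Bavard
duality \cite{Bavard}, this means that every real quasimorphism is a bounded distance from a homomorphism.
For amenable groups, the latter property is the one-dimensional shadow of two much stronger theorems:
such groups are Ulam stable (Kazhdan \cite{Kazhdan}), and their bounded cohomology vanishes with all dual
coefficients (Johnson \cite{Johnson}). We prove analogues of both for an arbitrary law.

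\begin{main_thm}
There is a universal constant $C$ such that the following holds for every group $G$ that obeys a law
of length $\ell$.
\begin{enumerate}
\item If $f:G \to \U(d)$ has defect at most $\epsilon \le C^{-\ell}$, there is a homomorphism
$\pi:G \to \U(d)$ with $\|f(g)-\pi(g)\| \le C\epsilon$ for all $g\in G$. In particular, $G$ is Ulam stable.
\item $H^2_b(G;V)=0$ for every dual module $V$ that is separable or reflexive. In particular, this holds
for every unitary representation.
\end{enumerate}
\end{main_thm}

Part (1) holds, with the same constant, for any unitarily invariant norm on $M_d(\C)$ that dominates the
operator norm, such as a Schatten norm. Calegari's theorem follows from the case $V=\R$ of (2), and also
from the case $d=1$ of (1); see \cite{BOT}. To our knowledge, neither part was known for $B(m,n)$.

Free groups are not Ulam stable \cite{Rolli}. The non-amenable groups known to be Ulam stable include many
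lattices of higher rank \cite{BOT,GLMR}, lamplighter groups and Thompson's groups \cite{FR}. Vanishing with
all separable dual coefficients is known, in all positive degrees, for lamplighter groups \cite{Monod_lamp}
and more generally for groups with commuting cyclic conjugates \cite{CFLM}. Those proofs rely on bounded
generation, on product structures or on commuting subgroups, none of which a law provides.

The argument of \cite{Calegari} evaluates a quasimorphism on a nearly extremal punctured torus and on its
finite covers. With nontrivial coefficients there is in general no fundamental class to evaluate on. We keep the idea of
playing an extremal configuration against the law, but replace the surfaces by a local-to-global principle,
Lemma~\ref{local_lemma}. It resembles the fact that a local geodesic in a tree cannot close up.
Substituting random elements into the law will produce a closed path to which this principle applies.

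We start with some standard material. The use of random walks and double ergodicity in bounded cohomology is due
to Burger--Monod \cite{BM} and Kaimanovich \cite{Kaimanovich}. We include the short proofs, because we need to
handle cochains that are only approximately equivariant, as is also done in \cite{GLMR}.

\begin{definition}
A {\em dual module} is a real Banach space $V=E^*$ on which $G$ acts by the adjoints of linear isometries of $E$.
A {\em $k$-cochain} is a bounded function $G^{k+1} \to V$, and cochains carry the supremum norm. The coboundary
of a $1$-cochain is $\delta\beta(x,y,z)=\beta(y,z)-\beta(x,z)+\beta(x,y)$. A $2$-cochain $c$ is a {\em cocycle} if
\begin{equation}\label{cocycle}
c(a,y,b)-c(a,y',b)=c(a,y,y')-c(y,y',b)
\end{equation}
for all $a,y,y',b \in G$. The group acts isometrically on cochains by
$$(g\cdot c)(x_0,\dots,x_k)=g\,c(g^{-1}x_0,\dots,g^{-1}x_k),$$
and the fixed cochains are called {\em equivariant}. The space $H^2_b(G;V)$ is the quotient of the equivariant cocycles
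by the coboundaries of equivariant $1$-cochains.
\end{definition}

Cochains are not assumed to be equivariant unless we say so. Until the proof of the Main Theorem, $G$ is countable.
Fix a symmetric probability measure $\mu$ on $G$ of full support, and let $X_n$ and $Z_n$ be independent right random walks
from the identity with step distribution $\mu$. A function of several variables in $G$ is {\em harmonic} if it satisfies
$F(x)=\sum_s \mu(s)F(xs)$ in each variable separately. For real functions, {\em subharmonic} is defined in the same way
with $\le$.

Put $m_n=\frac 1n\sum_{i=1}^n\mu^{*i}$ and fix a nonprincipal ultrafilter on $\mathbb N$. For a cochain $F$, let
$\overline F(x_0,\dots,x_k)$ be the weak* ultralimit of the averages
$$\sum_{s_0,\dots,s_k} m_n(s_0)\cdots m_n(s_k)\,F(x_0s_0,\dots,x_ks_k).$$
Then $\overline F$ is harmonic, because $\|\mu*m_n-m_n\|_1\le 2/n$. The operation $F \mapsto \overline F$ does not increase
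norms. It commutes with coboundaries, with permutations of the variables and with the action of $G$.

\begin{lemma}\label{harmonic_lemma}
Let $V$ be a dual Banach space. There are linear operators $P$ and $Q$ on $V$-valued cocycles, of norms at most $4$ and $9$,
such that $c=\delta Qc+Pc$, and $Pc$ is a harmonic alternating cocycle. Both operators commute with simultaneous left translation of
the variables, and with weak* continuous linear maps of $V$.
\end{lemma}
\begin{proof}
We have $c=\delta\beta$ for $\beta(x,y)=c(1,x,y)$. The symmetric part of $\beta$ is
$$\sigma(x,y)=\tfrac12\big(c(x,y,x)+c(x,x,x)\big).$$
So $c'=c-\delta\sigma$ is the coboundary of the antisymmetric cochain $\beta'=\beta-\sigma$, and is alternating.
Let $\tau(x,y)$ be the weak* ultralimit of the averages, over $s,t$ distributed according to $m_n$, of
$$c'(x,y,yt)-c'(x,xs,yt)=\beta'(x,y)-\beta'(xs,yt)+\beta'(y,yt)-\beta'(x,xs).$$
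The right hand side shows that $\delta\tau=c'-\overline{c'}$. Put $Pc=\overline{c'}$ and $Qc=\sigma+\tau$. The bounds and the
commutation properties are visible from the formulas for $\sigma$ and $\tau$ in terms of $c$.
\end{proof}

Separability enters through two classical theorems. The first says that a bounded martingale with values in a separable dual
space converges in the norm of $L^1$; see \cite{DU}, Chapters III and V.

\begin{lemma}[cf.\ \cite{BM,Kaimanovich}]\label{ergodic_lemma}
Let $V$ be a separable dual module, and let $F:G^2 \to V$ be bounded and harmonic.
\begin{enumerate}
\item For all $a,b \in G$, we have $\EE\|F(X_na,Z_nb)-F(X_n,Z_n)\| \to 0$ as $n\to\infty$.
\item If $F$ is equivariant, it is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The martingale $F(X_n,Z_n)$ converges in $L^1$, so the expected norm of its $(n+1)$st increment tends to zero. This expectation is
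the sum over $a,b$ of the quantities in (1), with the positive weights $\mu(a)\mu(b)$. This proves (1), which of course
applies to harmonic functions of one variable as well.

If $F$ is equivariant, then
\begin{align*}
\|F(x,z)-F(x,z')\| &\le \EE\|F(xX_n,z)-F(xX_n,z')\|\\
&=\EE\|F(1,X_n^{-1}x^{-1}z)-F(1,X_n^{-1}x^{-1}z')\|.
\end{align*}
The last term tends to zero by (1), since $X_n^{-1}$ is distributed like $X_n$. So $F$ does not depend on its second variable.
The first variable is treated in the same way.
\end{proof}

From now on, let $c$ be a harmonic alternating cocycle with values in a separable dual module $V$. Write $K$ for its set of values,
and note that $K=-K$.

\begin{definition}
A {\em gauge} is a $G$-invariant, weak* lower semicontinuous seminorm $N$ on $V$ with $N \le \|\cdot\|$. Given a gauge, put
$M=\sup_{v \in K}N(v)$, and for $t>0$ put
$$\omega(t)=\sup\Big\{\|v-v'\| \;:\; v,v' \in K,\ N\Big(\frac{v+v'}2\Big)\ge M-t\Big\}.$$
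The {\em radius} of a nonempty bounded set $Y \subset V$ is
$$\rad(Y)=\min_{\|u\|\le\|c\|}\ \sup_{v \in Y}N(v+u).$$
For nonempty $A \subset G$, put $R_A(x,z)=\rad\{c(x,y,z) : y \in A\}$.
\end{definition}

The minimum exists by weak* compactness, and $0\le R_A \le M$. The radius is $G$-invariant, and changes by at most $t$ if each
point of $Y$ is moved by at most $t$. If $V=\R$ and $N=|\cdot|$, then $M=\|c\|$ and $\omega(t)\le 2t$.

The second classical theorem is due to Asplund \cite{Asplund}: if $E^*$ is separable, every continuous convex function on $E$ is
Fr\'echet differentiable on a dense set. It supplies a useful gauge in general.

\begin{lemma}\label{gauge_lemma}
If $c$ is equivariant and nonzero, there is a gauge for which $M>0$ and $\omega(t) \to 0$ as $t \to 0$.
\end{lemma}
\begin{proof}
The function $\psi(e)=\sup_{v \in K}\langle e,v\rangle$ is a nonzero continuous seminorm on $E$. So it is Fr\'echet differentiable
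at some unit vector $e_0$ with $\psi(e_0)>0$. Put $N(v)=\sup_{g\in G}|\langle e_0,gv\rangle|$. This is a gauge. Since $K$ is
$G$-invariant, $M=\psi(e_0)$.

Let $v,v'\in K$ be as in the definition of $\omega(t)$. After applying an element of $G$ and a sign to both, we may assume that
$\langle e_0,v+v'\rangle \ge 2M-4t$. For $r=\sqrt t$ and any unit vector $e$,
\begin{align*}
r\langle e,v-v'\rangle&=\langle e_0+re,v\rangle+\langle e_0-re,v'\rangle-\langle e_0,v+v'\rangle\\
&\le \psi(e_0+re)+\psi(e_0-re)-2\psi(e_0)+4r^2.
\end{align*}
The last expression is $o(r)$, uniformly in $e$.
\end{proof}

The next lemma is the heart of the proof. It uses neither harmonicity nor equivariance.

\begin{lemma}[Local to global]\label{local_lemma}
Fix a gauge, a number $t>0$ and an integer $L \ge 2$. Let $A_0,\dots,A_L$ be finite subsets of $G$, with chosen points $x_j \in A_j$.
For $0<j<L$ and $y \in A_j$, write $v_j(y)=c(x_{j-1},y,x_{j+1})$. Suppose that for $0<j<L$,
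\begin{enumerate}
\item[(a)] $\|c(a,y,b)-v_j(y)\| \le t$ for all $(a,y,b) \in A_{j-1}\times A_j \times A_{j+1}$; and
\item[(b)] $\rad(v_j(A_j)) \ge M-t$.
\end{enumerate}
Define $t_2=t$ and $t_{D+1}=\omega(2t_D)+4t_D$. If $x_0=x_L$, then $M \le 2t_L$.
\end{lemma}
\begin{proof}
We show by induction on $D$ that
\begin{equation}\label{straight}
\|c(a,y,b)-v_j(y)\| \le t_D
\end{equation}
whenever $i<j<k\le i+D$ and $(a,y,b) \in A_i \times A_j \times A_k$. For $D=2$ this is (a). Assume it for some $D\ge 2$, let
$k=i+D+1$, and fix $a \in A_i$ and $b \in A_k$. For $i<j<k$ and $y \in A_j$, put
$$u_j(y)=c(a,y,b)-v_j(y).$$

Suppose $i<j<j'<k$, and let $y \in A_j$ and $y' \in A_{j'}$. The induction hypothesis applies to both terms on the right hand side
of \eqref{cocycle}. They are within $t_D$ of $v_j(y)$ and $v_{j'}(y')$ respectively, and so
\begin{equation}\label{constant}
\|u_j(y)-u_{j'}(y')\| \le 2t_D.
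\end{equation}
There are at least two indices strictly between $i$ and $k$. Hence any two of the vectors $u_j(y)$ are within $4t_D$ of each other,
and it is enough to find one of norm at most $\omega(2t_D)$.

Let $u=u_{i+2}(x_{i+2})$. Since $\|u/2\| \le \|c\|$, hypothesis (b) gives $y \in A_{i+1}$ with
$$N\big(v_{i+1}(y)+u/2\big) \ge M-t.$$
The vectors $v=v_{i+1}(y)$ and $v'=c(a,y,b)$ lie in $K$. Their midpoint is $v+u_{i+1}(y)/2$, which is within $t_D$ of $v+u/2$ by
\eqref{constant}. So $N$ is at least $M-2t_D$ at this midpoint, and
$$\|u_{i+1}(y)\|=\|v'-v\| \le \omega(2t_D).$$
This completes the induction.

If $x_0=x_L$, then $c(x_0,y,x_L)=0$ for all $y$, since $c$ is alternating. By \eqref{straight}, every vector in $v_1(A_1)$ then has
norm at most $t_L$. Now (b) gives $M-t \le t_L$.
\end{proof}

We will verify hypotheses (a) and (b) in the following two situations.
\begin{enumerate}
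\item[(I)] The cocycle $c$ is equivariant, and $N$ is any gauge. In this case put $\theta=0$.
\item[(II)] $V=\R$ with the trivial action, and $N=|\cdot|$. Moreover, there are a number $\theta \ge 0$ and a finite set
$S \subset G$ such that for all $x,z \in G$, some $s \in S$ satisfies $\|(xsz)\cdot c-c\| \le \theta$.
\end{enumerate}
In either situation, let $H=\{g \in G : \|g\cdot c-c\| \le \theta\}$. This set is closed under inversion. There is $p>0$ such that
\begin{equation}\label{recurrence}
\Pr(xX_nz \in H) \ge p \quad \text{for all } x,z \in G \text{ and } n \ge 1.
\end{equation}
Indeed, in (I) we have $H=G$. In (II), conditioning on $X_{n-1}$ shows that $p=\min_{s \in S}\mu(s)$ works.

\begin{lemma}\label{radius_lemma}
Assume \textnormal{(I)} or \textnormal{(II)}, and let $\eta>0$. There is a finite set $A\subset G$ containing $1$ such that for all
large $n$,
$$\Pr\big(R_A(X_n,Z_n) < M-\theta-\eta\big) \le \eta.$$
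\end{lemma}
\begin{proof}
If $F:G^2 \to \R$ is bounded and subharmonic, then $\EE F(xX_n,zZ_k)$ is nondecreasing in $n$ and in $k$. Its limit $F^*(x,z)$
is harmonic, and $F \le F^*\le\sup F$. Each $R_A$ is subharmonic: since $c$ is harmonic and $N$ is convex, one can average the
minimizing vectors $u$. The main point is to prove that
\begin{equation}\label{full_radius}
R_G^* \ge M-\theta \quad \text{everywhere}.
\end{equation}

Assume (I). Then $R_G^*$ is invariant and harmonic, so it is a constant $M'$ by Lemma~\ref{ergodic_lemma}. Since $R_G \le M'$, we
can choose vectors $u(x,z)$ of norm at most $\|c\|$ such that
$$N\big(c(x,y,z)+u(x,z)\big) \le M' \quad \text{for all } x,y,z\in G.$$
We may take $u$ to be equivariant, by choosing it for $x=1$ and translating. Because $c$ is harmonic, and $N$ is convex and weak* lower
semicontinuous, the same inequality holds with $\overline u$ in place of $u$. By Lemma~\ref{ergodic_lemma}, $\overline u$ is a
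constant vector $u_0$. As $K=-K$, every $v \in K$ satisfies $2N(v) \le N(v+u_0)+N(-v+u_0) \le 2M'$. Thus $M'\ge M$.

Assume (II). Put $F(x,z)=\sup_y c(x,y,z)$. This function is subharmonic, its supremum is $M$, and
$R_G(x,z)=\frac12(F(x,z)+F(z,x))$. So it suffices to show that $m=\inf F^*$ is at least $M-\theta$. Observe that
\begin{equation}\label{almost_invariant}
|F^*(gx,gz)-F^*(x,z)| \le \theta \quad \text{for all } g \in H \text{ and } x,z\in G.
\end{equation}
Given $\kappa>0$, choose $x,z,x',z'$ with $F^*(x,z)>M-p\kappa/4$ and $F^*(x',z')<m+p\kappa/4$. By harmonicity and Markov's
inequality, each of the inequalities
$$F^*(x,zX_n) \ge M-\kappa, \qquad F^*(x'X_n^{-1},z') \le m+\kappa$$
fails with probability at most $p/4$. Put $g=zX_nx'^{-1}$. Then $gz'$ and $g^{-1}x$ are obtained from $zX_n$ and $x'X_n^{-1}$,
respectively, by right multiplication with fixed elements. So for large $n$, Lemma~\ref{ergodic_lemma}(1) shows that the inequalities
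$$F^*(x,gz') \ge M-2\kappa, \qquad F^*(g^{-1}x,z') \le m+2\kappa$$
both hold with probability greater than $1-p$. By \eqref{recurrence}, they hold for some $g \in H$. Now \eqref{almost_invariant}
gives $M-m \le \theta+4\kappa$. Since $\kappa$ is arbitrary, \eqref{full_radius} follows.

To finish, choose $n_0$ with $\EE R_G(X_{n_0},Z_{n_0})>R_G^*(1,1)-\eta^2$. By weak* compactness, $R_A$ increases pointwise to $R_G$
as $A$ runs through an exhaustion of $G$ by finite sets. So there is a finite set $A \ni 1$ for which
$$\EE R_A(X_n,Z_n)>R_G^*(1,1)-\eta^2$$
holds at $n=n_0$, and hence, by subharmonicity, for all $n \ge n_0$. For these $n$, the nonnegative random variable
$(R_G^*-R_A)(X_n,Z_n)$ has expectation less than $\eta^2$. The lemma follows from Markov's inequality and \eqref{full_radius}.
\end{proof}

The law is used only in the next step.

\begin{proposition}\label{vanishing_prop}
Suppose that $G$ obeys a law of length $\ell$. In situation \textnormal{(I)} we have $c=0$, and in situation \textnormal{(II)} we
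have $\|c\| \le 100^\ell\,\theta$.
\end{proposition}
\begin{proof}
In situation (I), suppose $c \ne 0$ and use the gauge of Lemma~\ref{gauge_lemma}.

Replace each variable of the law by a product of two new variables, using different new variables for different old ones. The result is
a law of length $L=2\ell$, in at most $L$ variables, in which adjacent letters always involve different variables. Substitute
independent random elements of distribution $\mu^{*n}$ for the variables, and let $s_1,\dots,s_L$ be the values of the successive
letters. Then $s_1\cdots s_L=1$, and each pair $(s_j^{-1},s_{j+1})$ is distributed like $(X_n,Z_n)$. By \eqref{recurrence}, all the
$s_j$ lie in $H$ with probability at least $p^L$.

Let $0<\eta<p^L/(2L)$, and take $A$ from Lemma~\ref{radius_lemma}. Apply Lemma~\ref{ergodic_lemma}(1) to the finitely many functions
$c(\cdot,y,\cdot)$ with $y\in A$. For large $n$ and each $0<j<L$, we find that with probability at least $1-2\eta$,
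\begin{gather*}
\|c(s_j^{-1}a,y,s_{j+1}b)-c(s_j^{-1},y,s_{j+1})\| \le \eta \quad \text{for all } a,y,b \in A,\\
R_A(s_j^{-1},s_{j+1}) \ge M-\theta-\eta.
\end{gather*}
So there is an outcome for which these inequalities hold for every $j$, and all the $s_j$ lie in $H$. Fix such an outcome. Put
$x_0=1$, $x_j=s_1\cdots s_j$ and $A_j=x_jA$. Then $x_0=x_L$, and
$$(A_{j-1},A_j,A_{j+1})=x_j\,(s_j^{-1}A,\,A,\,s_{j+1}A).$$
Since $\|x_j\cdot c-c\| \le L\theta$, translating the inequalities above by $x_j$ gives hypotheses (a) and (b) of
Lemma~\ref{local_lemma}, with $t=\eta+2L\theta$. Therefore $M \le 2t_L$.

Now let $\eta \to 0$. In situation (I) we have $t \to 0$, hence $t_L \to 0$, contrary to $M>0$. In situation (II) we have
$t_{D+1} \le 8t_D$, and so $\|c\|=M \le 4L\cdot 8^{L-2}\theta \le 100^\ell\,\theta$.
\end{proof}

It remains to assemble the pieces. For part (1) we follow Kazhdan's scheme \cite{Kazhdan}, in which one solves a linearized problem
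and iterates.

\begin{proof}[Proof of the Main Theorem]
We begin with (2). Let $c$ be an equivariant cocycle, and suppose first that $G$ is countable and $V$ is separable. In
Lemma~\ref{harmonic_lemma}, both $Pc$ and $Qc$ are equivariant. Proposition~\ref{vanishing_prop} gives $Pc=0$, so $c$ has the
equivariant primitive $Qc$, of norm at most $9\|c\|$.

In general, apply this to each finitely generated subgroup $\Gamma$ of $G$. If $V$ is reflexive, first replace it by the closed span of
$c(\Gamma^3)$, which is a separable dual module for $\Gamma$. The primitives so obtained are uniformly bounded. Take their pointwise weak*
limit along an ultrafilter on the finitely generated subgroups which, for each $g\in G$, contains the set of $\Gamma$ with $g \in \Gamma$.
This limit is an equivariant primitive of $c$.

We turn to (1). The same ultralimit argument, now using compactness of $\U(d)$, reduces us to countable $G$. Let $\|\cdot\|$ be any
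unitarily invariant norm on $M_d(\C)$ that dominates the operator norm. Such a norm is submultiplicative and is preserved by taking
adjoints. Suppose that $f$ has defect at most $\epsilon$, where $0<\epsilon \le 1$. Below, $O(\cdot)$ denotes a bound in norm with a universal constant.

Let $V$ be the real space of skew-Hermitian matrices. Write $\sk(T)=(T-T^*)/2$, and let $\rho(g)$ be the isometry of $V$ given by
conjugation by $f(g)$. If $T$ is unitary, then $T=1+\sk(T)-\frac12(T-1)^*(T-1)$. Consequently, a product of at most four unitaries
$T_i=1+O(\epsilon)$ equals $1+\sum_i\sk(T_i)+O(\epsilon^2)$. Define
$$T(x,y)=f(x)f(x^{-1}y)f(y)^{-1}, \qquad \beta=\sk(T), \qquad c=\delta\beta.$$
Then $\|T(x,y)-1\| \le \epsilon$, and $c$ is a cocycle of norm $O(\epsilon)$. Since $T(1,y)=f(1)$ does not depend on $y$, we have
$c(1,g,gh)=\beta(g,gh)$. The identity
$$T(gx,gy)=T(g,gx)^{-1}\cdot f(g)T(x,y)f(g)^{-1}\cdot T(g,gy)$$
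gives $\beta(gx,gy)=\rho(g)\beta(x,y)-\beta(g,gx)+\beta(g,gy)+O(\epsilon^2)$, and hence
$$c(gx,gy,gz)=\rho(g)c(x,y,z)+O(\epsilon^2).$$
Put $\gamma=Qc$ and $c_0=Pc$, so that $c=\delta\gamma+c_0$. By Lemma~\ref{harmonic_lemma}, both have norm $O(\epsilon)$, and
\begin{equation}\label{approx}
\begin{split}
\gamma(gx,gy)&=\rho(g)\gamma(x,y)+O(\epsilon^2),\\
c_0(gx,gy,gz)&=\rho(g)c_0(x,y,z)+O(\epsilon^2).
\end{split}
\end{equation}

We claim that $\|c_0\|=O(100^\ell\epsilon^2)$. Because $\U(d)$ is compact, there is a finite set $S \subset G$ such that $f(S)$ is
$\epsilon$-dense in $f(G)$. Given $x,z \in G$, choose $s \in S$ with $\|f(s)-f(x^{-1}z^{-1})\| \le \epsilon$, and put $g=xsz$. Then
$f(g)$ is within $3\epsilon$ of $f(x)f(x^{-1}z^{-1})f(z)$. This product is within $2\epsilon$ of $f(1)$, and $f(1)$ is within
$\epsilon$ of $1$. So $\|f(g)-1\| \le 6\epsilon$, and $\rho(g)$ moves each value of $c_0$ by $O(\epsilon^2)$.
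By \eqref{approx}, translating the variables by $g$ changes $c_0$ by $O(\epsilon^2)$.

It follows that for every linear functional $\lambda$ on $V$ of norm at most $1$, the real cocycle $\lambda\circ c_0$ is in situation
(II), with $\theta=O(\epsilon^2)$. The size of $S$ depends on $d$, but it does not enter the bound in
Proposition~\ref{vanishing_prop}. That proposition therefore proves the claim.

Now define $f'(g)=e^{-\gamma(1,g)}f(g)$. This is a unitary matrix, and $f'(g)=f(g)+O(\epsilon)$. Using \eqref{approx}, we compute
\begin{align*}
f'(g)f'(h)f'(gh)^{-1}&=e^{-\gamma(1,g)}\,e^{-\rho(g)\gamma(1,h)}\,T(g,gh)\,e^{\gamma(1,gh)}\\
&=1-\gamma(1,g)-\gamma(g,gh)+c(1,g,gh)+\gamma(1,gh)+O(\epsilon^2)\\
&=1+c_0(1,g,gh)+O(\epsilon^2).
\end{align*}
So there is a universal constant $C_0 \ge 1$ such that $f'$ is within $C_0\epsilon$ of $f$, and has defect at most
$C_0100^\ell\epsilon^2$. Put $C=200C_0$. If $\epsilon \le C^{-\ell}$, the defect of $f'$ is at most $\epsilon/2$. Repeating the
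construction gives a sequence of maps that converges uniformly to a homomorphism within $2C_0\epsilon$ of $f$.
\end{proof}

\begin{corollary}
Let $G$ obey a law.
\begin{enumerate}
\item If $G$ has finite exponent, then every map $G \to \U(d)$ of small enough defect is uniformly close to a representation with finite
image, with estimates that depend only on the exponent.
\item Every quasi-cocycle of $G$ with values in a unitary representation is a bounded distance from a cocycle. In particular, if $G$ has
Kazhdan's property \textnormal{(T)}, then all such quasi-cocycles are bounded; this is property \textnormal{(TT)} of \cite{Monod_book}.
\item If $G$ is countable, then stable commutator length vanishes in every countable group that is measure equivalent to $G$.
\end{enumerate}
\end{corollary}
\begin{proof}
Statement (1) follows from Burnside's theorem that complex linear groups of finite exponent are finite. For (2), the coboundary of a
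quasi-cocycle is a bounded cocycle, so it has a bounded primitive, which we subtract. For (3), let $\Lambda$ be measure equivalent to $G$.
Monod and Shalom (\cite{MS}, \S4) proved that the second bounded cohomology of $\Lambda$ with coefficients in a separable unitary
representation injects into that of $G$ with coefficients in the induced unitary representation. Hence $H^2_b(\Lambda;\R)=0$, and
Bavard duality applies.
\end{proof}

\begin{remark}
In situation (I), the proof of Proposition~\ref{vanishing_prop} needs the law to hold only with probability bounded away from zero, for
infinitely many $n$. So if $G$ is countable and $H^2_b(G;V)\ne 0$ for some separable dual module $V$, then for every nontrivial word, the
probability that it vanishes at independent elements of distribution $\mu^{*2n}$ tends to zero.
\end{remark}

\begin{remark}
Kazhdan's theorem holds on Hilbert spaces of infinite dimension, but part (1) of the Main Theorem does not. Alpeev \cite{Alpeev} showed that
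stability in this stronger sense fails for lamplighter groups over non-amenable groups, and a lamplighter group over $B(m,n)$ obeys a law.
\end{remark}

\begin{remark}
The note \cite{Calegari} ends by asking whether the stable length associated to some other word can be nonzero in a group with a law.
An example of S.~Ivanov \cite{Ivanov} shows that it can. In his group, a certain word $v$ takes exactly one nontrivial value $z$, which is
central and has infinite order. The group therefore obeys the law $[v,t]$, where $t$ is a new variable, and $z$ has stable $v$-length $1$.
\end{remark}

The normalized Hilbert--Schmidt norm is not submultiplicative, so the argument above does not cover it. De Chiffre, Ozawa and Thom
\cite{DOT} proved that if $G$ is amenable, then a map $G \to \U(d)$ of small defect in this norm is uniformly close to a corner of a
representation of slightly larger dimension.

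\begin{question}
Is the same true for every group that obeys a law?
\end{question}

\end{document}
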